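\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,dsfont,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A nonclassical hydrodynamic limit]{A nonclassical hydrodynamic limit of the driven Kawasaki dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a driven Kawasaki dynamics of Ising spins under Euler scaling. The dynamics has positive local rates, product invariant measures and a cubic flux, and it is not attractive. Its symmetric noise has a strength~$\gamma$ that does not grow with the system size~$N$. We determine the limit $N\to\infty$ followed by $\gamma\to0$ for every measurable initial profile and for all times. In general the limit is not the entropy solution. It is the weak solution whose modulus is an entropy solution and whose sign is transported, and it contains undercompressive shocks. If the initial profile changes sign $k$ times, the limiting mean square error at fixed~$\gamma$ is at most of order~$k\gamma$. The main tool is a local equilibrium estimate at the maxima of the height function.
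\end{abstract}

\maketitle
\tableofcontents

\section*{Notations and conventions}

\begin{itemize}
\item $C$ stands for a finite universal constant. Subscripts, as in $C_T$, indicate further dependencies.
\item Functions on $\T=\R/\Z$ and configurations on $\Z/N\Z$ are extended periodically. Points of space-time are written $z=(t,\theta)$.
\item The time horizon $T$ is arbitrary but fixed, and $\|\cdot\|_T$ is the supremum norm on $[0,T]\times[0,1]$.
\item $\nu_m$ is the law of independent $\pm1$ spins of mean~$m$, and $\tau_n$ is the shift by~$n$. A function is local if it depends on finitely many spins.
\item $\mu(F)$ is the integral of $F$ with respect to~$\mu$, and $\Ent(\mu|\nu)$ is the relative entropy.
\end{itemize}

\section{Introduction and main results}

A hydrodynamic limit is a law of large numbers for the conserved density of a stochastic lattice dynamics. For the reversible Kawasaki dynamics of continuous spins the limit is a nonlinear heat equation~\cite{GPV}. The two-scale approach of Grunewald, Otto, Villani and Westdickenberg~\cite{GOVW}, refined by Dizdar, Menz, Otto and Wu~\cite{DMOW}, makes this limit quantitative without any monotonicity of the dynamics. In that setting the equilibrium measures determine the equation, and the equation determines the evolution.

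The second half of this statement fails once the dynamics is driven. The macroscopic equation is then a conservation law. It develops shocks and has many weak solutions, and one has to find out which of them the microscopic system selects. The relative entropy method~\cite{Yau,OVY} applies only up to the first shock. Attractive systems select the entropy solution of Kruzhkov~\cite{Kru}, whatever the shape of the flux; see~\cite{Rez,BGRS}, and~\cite{BNTT,SSS} for examples with non-convex flux. For non-attractive systems, Fritz introduced a compensated compactness method~\cite{Fri,FT,FN}. It needs a symmetric noise whose strength diverges with~$N$, and for one conservation law it again leads to the entropy solution. The same selection rule underlies the extremal current principle of the physics literature~\cite{PS}. On the other hand, diffusive-dispersive regularizations of a non-convex conservation law are known to select other, \emph{nonclassical} solutions~\cite{JMS,HL}.

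In this article we determine the evolution selected by a non-attractive Kawasaki dynamics with non-convex flux and weak noise. Our results are:
\begin{itemize}
\item The hydrodynamic limit for arbitrary initial data and all times, with an error bound in terms of the noise strength (Theorem~\ref{t_main}). The limit is nonclassical.
\item For every fixed noise strength, all limit points are weak solutions and obey the second law of thermodynamics (Theorem~\ref{t_weak}).
\item For every fixed noise strength, extrema of the macroscopic height function are never created and erode only slowly (Theorem~\ref{t_extrema}).
\end{itemize}
We are not aware of an earlier derivation of a nonclassical evolution from a particle system for general initial data. Section~\ref{s_setting} introduces the model and the limit, and Section~\ref{s_results} contains the statements.

\subsection{The driven Kawasaki dynamics and its Euler equation}\label{s_setting}

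The state space is $X_N=\{-1,1\}^{\Z/N\Z}$. We write $x^n$ for the configuration $x$ with the spins $x_n$ and $x_{n+1}$ exchanged. For $0<\gamma\le1$, let $X(t)$ be the Markov process with generator
\begin{equation}\label{e_generator}
\cL F(x)=\sum_n c_n(x)\big(F(x^n)-F(x)\big),\qquad
c_n=\gamma+\mathds{1}_{\{x_{n-1}=x_{n+1}=x_{n+2}=-x_n\}} .
\end{equation}
The \emph{noise} exchanges neighboring spins at rate~$\gamma$. The \emph{drive} performs the moves
\[
{-}{+}{-}{-}\ \to\ {-}{-}{+}{-}\qquad\text{and}\qquad {+}{-}{+}{+}\ \to\ {+}{+}{-}{+}
\]
at rate one. The rates are of Katz-Lebowitz-Spohn type~\cite{KLS}. In the variables $b_n=\mathds{1}_{\{x_n\neq x_{n+1}\}}$, the drive is the dimer dynamics of~\cite{BGS}. The process is not attractive for any~$\gamma$, because the third spin of ${-}{+}{-}{-}$ turns positive faster than the third spin of ${+}{+}{-}{-}$. The identity
\begin{equation}\label{e_telescope}
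c_n(x^n)-c_n(x)=b_nb_{n+1}-b_{n-1}b_n
\end{equation}
shows that every $\nu_m$ is invariant, for the full dynamics and for the drive alone.

The current across the bond $(n,n+1)$ is $j_n=c_n\,(x_n-x_{n+1})$. Its equilibrium mean is
\[
f(m):=\nu_m(j_n)=\tfrac12(m^3-m).
\]
Hence the Euler equation is the cubic conservation law
\begin{equation}\label{e_euler}
\partial_t\zeta+\partial_\theta f(\zeta)=0 .
\end{equation}
The thermodynamic entropy and its flux are the even functions
\[
s(m)=\tfrac{1+m}2\ln(1+m)+\tfrac{1-m}2\ln(1-m),\qquad q(m)=\int_0^m f's' .
\]
Both are continuous on $[-1,1]$, and $s''\ge1$.

We describe the system by its height function $H_n(t)$, $n\in\Z$. It satisfies $H_0(0)=0$ and $H_n-H_{n-1}=X_n$, and an exchange across $(n,n+1)$ changes only $H_n$ and its periodic copies. Thus $\cL H_n=-j_n$. Interpolating linearly in space, we set
\[
h^N(t,\theta)=\frac1N H_{N\theta}(Nt).
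\]
Then $\partial_\theta h^N$ is the spin configuration, viewed as a step function.

\begin{definition}[Renormalized solution]\label{d_solution}
Let $\zeta_0:\T\to[-1,1]$ be measurable and set
\[
h_0(\theta)=\int_0^\theta\zeta_0,\qquad V_0(\theta)=\int_0^\theta|\zeta_0| .
\]
Let $\Phi$ be the Lipschitz function with $h_0=\Phi\circ V_0$; if $\zeta_0=0$, take the identity. It satisfies $|\Phi'|=1$ a.e. Let $\bar V$ be the viscosity solution of $\partial_t\bar V+f(\partial_\theta\bar V)=0$ with $\bar V(0)=V_0$. We define
\[
\bar h=\Phi\circ\bar V,\qquad \zeta=\partial_\theta\bar h .
\]
\end{definition}

Since $f$ is odd, $\zeta$ is a weak solution of~\eqref{e_euler}. Its modulus $\partial_\theta\bar V$ is the entropy solution with initial data $|\zeta_0|$, and its sign is transported with velocity $f(\zeta)/\zeta$. This is the one-component case of the solution concept for the Keyfitz-Kranzer system developed in~\cite{Fre,Pan00}.

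\begin{definition}[Sign changes]
Let $g$ be a Lipschitz function with periodic derivative. A \emph{zigzag} of length $2l\geq 2$ consists of points $\theta_1<\dots<\theta_{2l+1}=\theta_1+1$ with $(-1)^i\big(g(\theta_i)-g(\theta_{i+1})\big)>0$ for $1\le i\le 2l$. The number of sign changes of $g'$ is the supremum of the lengths of all zigzags. It is zero if $g$ is monotone.
\end{definition}

\subsection{Main results of this article}\label{s_results}

Throughout, $\zeta_0:\T\to[-1,1]$ is measurable. Our only assumption on the initial distributions is that $h^N(0,\cdot)\to h_0$ uniformly on $[0,1]$ in probability.

\begin{theorem}[Nonclassical hydrodynamic limit]\label{t_main}
For every $\zeta_0$ and every $T$,
\begin{equation}\label{e_main_1}
\lim_{\gamma\to0}\ \limsup_{N\to\infty}\ \E\,\|h^N-\bar h\|_T^2=0 .
\end{equation}
If $\zeta_0$ has $k<\infty$ sign changes, then for every $0<\gamma\le1$
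\begin{equation}\label{e_main_2}
\limsup_{N\to\infty}\ \E\,\|h^N-\bar h\|_T^2\le C_T\,k\,\gamma .
\end{equation}
\end{theorem}

Theorem~\ref{t_main} is proved in Section~\ref{s_main}. Up to a constant, $\|h^N-\bar h\|_T$ dominates $\sup_{t\le T}|X(Nt)-\zeta(t)|_{H^{-1}}$, which is the norm used in~\cite{DMOW}.

\begin{remark}
If $\zeta_0$ has one sign, then $k=0$, and~\eqref{e_main_2} gives convergence to the entropy solution for every fixed~$\gamma$. In contrast, take $\zeta_0=m\operatorname{sgn}\sin(2\pi\theta)$ with $0<m\le1$. Then
\[
\zeta(t,\theta)=\zeta_0\big(\theta-tf(m)/m\big).
\]
Since $f'(\pm m)>f(m)/m$, both jumps are undercompressive, and $\zeta$ is not the entropy solution on any time interval. By~\eqref{e_main_2}, the dynamics stays away from the entropy solution for every sufficiently small fixed~$\gamma$.
\end{remark}

\begin{remark}
For fixed $\gamma$ and $k>0$ we locate all limit points up to an error $C_T\sqrt{k\gamma}$, but we do not show that there is only one. We also obtain no rate in~$N$.
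\end{remark}

The other two results hold for every fixed $0<\gamma\le1$. The functions $h^N$ are $1$-Lipschitz in~$\theta$, and their time increments are dominated by rescaled Poisson processes. Hence their laws are tight, with limits concentrated on uniformly Lipschitz functions. We call $h:[0,T]\times\R\to\R$ a \emph{limit point} if it lies in the support of a subsequential limit law.

\begin{theorem}[Euler equation and second law]\label{t_weak}
Let $h$ be a limit point and $u=\partial_\theta h$. Then
\begin{equation}\label{e_weak}
\partial_th+f(u)=0\quad\text{a.e.}\qquad\text{and}\qquad \partial_ts(u)+\partial_\theta q(u)\le0
\end{equation}
in the sense of distributions.
\end{theorem}

We prove Theorem~\ref{t_weak} in Section~\ref{s_weak}. The difficulty is that the two-block estimate of~\cite{GPV} does not reach macroscopic blocks on the Euler scale. This is one reason for the diverging noise in~\cite{Fri,FT,FN}. We exclude oscillations by studying running maxima of the height instead.

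For a strictly convex flux, a single entropy inequality characterizes the entropy solution~\cite{Pan94,DOW}. For the cubic flux it does not, and the next result supplies the missing information.

\begin{definition}[Tracer]
Let $\gamma\ge0$. A \emph{$\gamma$-tracer} of $h$ starting at $(t_0,\theta_0)$ is a $2$-Lipschitz curve $Y:[t_0,T]\to\R$ with $Y(t_0)=\theta_0$ such that $t\mapsto h(t,Y(t))$ is $2\gamma$-Lipschitz.
\end{definition}

\begin{theorem}[Evolution of extrema]\label{t_extrema}
Let $h$ be a limit point and $u=\partial_\theta h$.
\begin{itemize}
\item[(i)] A $\gamma$-tracer of $h$ starts at every point.
\item[(ii)] The integral $\int_0^1|u(t,\theta)|\,d\theta$ and the number of sign changes of $u(t,\cdot)$ are non-increasing on $[0,T]$.
\end{itemize}
\end{theorem}

The proof is given in Section~\ref{s_extrema}. Part~(i) is elementary: the drive changes the height only at a site whose old height is also attained two sites to the left. Part~(ii) needs a blow-up argument. Together they allow us to unfold $h$ into a monotone function, on whose slopes the flux is convex.

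\section{Proof of Theorem~\ref{t_weak}}\label{s_weak}

Later we will need~\eqref{e_weak} for blow-ups of limit points as well. We therefore prove it for a class of limits that is closed under blow-up.

We construct the process from Poisson clocks. Every bond carries a drive clock of rate one and a noise clock of rate~$\gamma$. Let $\PP$ be the joint law of the initial configuration and the clocks. For $g:X_N\to[0,\infty)$ set
\[
D_n(g)=\sum_{x}\Big(\sqrt{g(x^n)}-\sqrt{g(x)}\Big)^2 .
\]

\begin{definition}[Scaling limit]\label{d_scaling}
Let $\Omega$ be $(0,T)\times\R$ or $\R^2$. Consider a sequence of system sizes~$N$, scales $L\le N$ with $L\to\infty$, events $A$ with $\ln\PP(A)=o(L)$, and microscopic space-time points. We take these points as the origin of time, space and height, and we require that every compact subset of $\Omega$, dilated by~$L$, eventually lies after the initial time. Let $\QQ=\PP(\,\cdot\,|A)$, and let $\mu_t$ be the law of $X(Lt)$ under~$\QQ$. We call $(h,\cD,\lambda)$ a \emph{scaling limit} on $\Omega$ if, along such a sequence:
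\begin{itemize}
\item[(i)] $L^{-1}H_{L\theta}(Lt)$ converges locally uniformly in $\QQ$-probability to the deterministic Lipschitz function~$h$.
\item[(ii)] The measures $\sum_nD_n(\mu_t)\,dt\,\delta_{n/L}(d\theta)$ converge vaguely to the Radon measure~$\cD$.
\item[(iii)] The $\lambda_z$, $z\in\Omega$, are probability measures on $[-1,1]$, and for every local function $F$
\[
\mu_t(F\circ\tau_{\lfloor L\theta\rfloor})\ \rightharpoonup\ \int\nu_m(F)\,\lambda_{(t,\theta)}(dm)\qquad\text{weakly-$*$ in }L^\infty_{loc}(\Omega).
\]
\end{itemize}
\end{definition}

We call $\cD$ the dissipation measure. Two simple facts will be used often. Events of $\PP$-probability at most $e^{-cL}$, $c>0$, are negligible under~$\QQ$. And since~\eqref{e_generator} is invariant under $x\mapsto-x$, the class of scaling limits is invariant under $h\mapsto-h$.

\begin{lemma}\label{l_scaling}
\begin{itemize}
\item[(a)] Every limit point is the first component of a scaling limit on $(0,T)\times\R$.
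\item[(b)] Let $(h,\cD,\lambda)$ be a scaling limit with $\cD(B_r(z))=O(r)$ as $r\to0$. Then, along a sequence $r\to0$, the triples
\[
\Big(\frac{h(z+r\,\cdot)-h(z)}r,\ \frac{\cD(z+r\,\cdot)}r,\ \lambda_{z+r\,\cdot}\Big)
\]
converge to a scaling limit on $\R^2$, which we call a blow-up at~$z$.
\end{itemize}
\end{lemma}

\begin{proposition}[Absence of oscillations]\label{p_dirac}
For every scaling limit, with $u=\partial_\theta h$, we have $\lambda_z=\delta_{u(z)}$ and $\partial_th+f(u)=0$ almost everywhere.
\end{proposition}

\begin{proposition}[Entropy inequality]\label{p_entropy}
Every scaling limit satisfies $\partial_ts(u)+\partial_\theta q(u)\le0$.
\end{proposition}

Theorem~\ref{t_weak} follows from Lemma~\ref{l_scaling}(a) and the two propositions. We prove the lemma now, and the propositions in Sections~\ref{s_dirac} and~\ref{s_entropy}.

\begin{proof}[Proof of Lemma~\ref{l_scaling}]
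(a) Take $L=N$ and $A=\{\|h^N-h\|_T\le\eps_N\}$. Along a subsequence we can let $\eps_N\to0$ so slowly that $\PP(A)\ge1/N$. This gives~(i). Let $\PP^{eq}$ be the law of the process started from~$\nu_0$. Then $d\QQ/d\PP^{eq}\le N2^N$.

Write $\mathcal SF(x)=\sum_n(F(x^n)-F(x))$. For $\eps>0$ set $g_t=\sqrt{\mu_t+\eps}$ and $U_t=-\gamma\,\mathcal Sg_t/g_t$. The symmetric operator $\gamma\mathcal S+U_t$ annihilates the positive function $g_t$, so it is non-positive by the Perron-Frobenius theorem. The drive preserves $\nu_0$, so its quadratic form is non-positive too. The Feynman-Kac formula gives
\[
\E^{eq}\exp\Big(N\int_0^TU_t(X(Nt))\,dt\Big)\le1 .
\]
By the entropy inequality, $N\int_0^T\mu_t(U_t)\,dt\le\ln(N2^N)$. Letting $\eps\to0$ we get
\[
\frac\gamma2\int_0^T\sum_{n=1}^ND_n(\mu_t)\,dt\le\ln2+\frac{\ln N}N .
\]
So (ii) holds along a subsequence. Along a further subsequence, the weak limits in~(iii) exist and are given by probability measures on $\{-1,1\}^\Z$. By the last bound these measures are invariant under adjacent transpositions. De Finetti's theorem yields~(iii).

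(b) The triples converge along a subsequence by compactness. For each fixed $r\le1$, the rescaled triple is obtained from the original sequence by moving the origin and replacing $L$ with~$rL$. A diagonal argument completes the proof.
\end{proof}

\subsection{Local equilibrium at a maximum of the height}

Let $R$ be a large integer and $\beta=R^{-3/4}$. Let $I\subset\Z$ be an interval with $|I|+2R<N$, and let $\phi_n$, $n\in\Z$, be real numbers. We replace the maximum of $H_n-\phi_n$ over~$I$ by
\begin{equation}\label{e_softmax}
G=\frac1\beta\ln\sum_{n\in I}e^{\beta(H_n-\phi_n)},\qquad \pi_n=e^{\beta(H_n-\phi_n-G)}\,\mathds{1}_{\{n\in I\}} .
\end{equation}
The exponential is familiar from the microscopic Cole-Hopf transform~\cite{Gar}. The weights $\pi_n$ depend only on the spins and sum to one, and $G$ differs from the maximum by at most $\beta^{-1}\ln|I|$. An exchange across $(n,n+1)$ changes $G$ by $\pi_n(x_{n+1}-x_n+O(\beta))$. Hence
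\[
\cL G=-\sum_n\pi_nj_n+O(\beta).
\]

Now consider a scaling limit, a rectangle $[t_1,t_2]\times[a,b]\subset\Omega$ with $b-a<1$, and a smooth function~$\phi$. Take $I=[La,Lb]\cap\Z$, take $\phi_n=L\phi(t,n/L)$ at the microscopic time~$Lt$, and let
\[
M(t)=\max_{[a,b]}\,(h-\phi)(t,\cdot).
\]
The Dynkin martingale of $G$ has bounded jumps, and its predictable quadratic variation grows at a bounded rate. So it exceeds $\eps L$ only with exponentially small $\PP$-probability, and it is $o(L)$ in $\QQ$-probability. Since $\cL G$ is bounded, we obtain for fixed~$R$
\begin{equation}\label{e_dynkin}
M(t_2)-M(t_1)=-\int_{t_1}^{t_2}\mu_t\Big(\sum_n\pi_n\big(\partial_t\phi(t,\tfrac nL)+j_n\big)\Big)dt+O(\beta)+o(1).
\end{equation}

The next lemma evaluates the right hand side. It is essential that the error contains no factor depending on the length of~$I$.

\begin{lemma}\label{l_marker}
Let $\mu$ be a probability measure on $X_N$, and let $S\subset I$ satisfy $S-R\subset I$. For $n\in S$, let $p_n\in[-2,2]$ satisfy $|\phi_{n\pm R}-\phi_n\mp p_nR|\le1$, and let $v_n$ be the mean spin in a given block of $R$ consecutive sites in $[n-R,n+R]$. Set
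\[
D=\sum_{\dist(i,S)\le R}D_i(\mu),\qquad [F_n]=\sum_{n\in S}\mu(\pi_nF_n).
\]
There are constants $C_R$ and $\eps_R$, with $\eps_R\to0$ as $R\to\infty$, such that
\begin{equation}\label{e_marker_1}
\big|[j_n-f(v_n)]\big|+\big|[x_n-v_n]\big|+[(p_n-v_n)_+]\le\eps_R+C_RD .
\end{equation}
If also $S+R\subset I$, then
\begin{equation}\label{e_marker_2}
\big|[j_n-f(p_n)]\big|+\big|[x_n-p_n]\big|\le\eps_R+C_RD .
\end{equation}
\end{lemma}

\begin{proof}
Let $g_n=\pi_n\mu$ and $d_n=\sum_{|i-n|\le R}D_i(g_n)$. An exchange across $(i,i+1)$ multiplies $\pi_n$ by $1+O(\beta(\mathds{1}_{\{i=n\}}+\pi_i))$. Therefore
\[
D_i(g_n)\le2\sum_x\pi_n(x)\Big(\sqrt{\mu(x^i)}-\sqrt{\mu(x)}\Big)^2+C\beta^2\mu\big(\pi_n(\mathds{1}_{\{i=n\}}+\pi_i)\big).
\]
Since the weights sum to one,
\begin{equation}\label{e_dn}
\sum_{n\in S}d_n\le2D+C\beta^2 .
\end{equation}

A transposition of two sites in $[n-R,n+R]$ is a product of adjacent transpositions in which each bond occurs at most twice. So it changes $\sqrt{g_n}$ by at most $C\sqrt{Rd_n}$ in $\ell^2(X_N)$, and it changes $g_n$ by at most $C\sqrt{\mu(\pi_n)Rd_n}$ in $\ell^1(X_N)$. Up to an error of this size, the $g_n$-integral of a product of $d\le4$ distinct spins in $[n-R,n+R]$ therefore depends only on~$d$.

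Let $v_n^-$ and $v_n^+$ be the mean spins in $(n-R,n]$ and in $(n,n+R]$. A product of $d$ block means is, up to $O(1/R)$, an average of products of $d$ distinct spins. Moreover, $j_n$ is a multilinear polynomial in four spins, and it takes the value $f(m)$ when all variables equal~$m$. Hence
\begin{multline*}
|g_n(j_n-f(v_n))|+|g_n(x_n-v_n)|+g_n\big((v_n-v_n^\pm)^2\big)\\
\le C\Big(\frac{\mu(\pi_n)}R+\sqrt{\mu(\pi_n)Rd_n}\Big).
\end{multline*}
We sum over $n$ and use the Cauchy-Schwarz inequality and~\eqref{e_dn}:
\begin{equation}\label{e_marker_3}
\big|[j_n-f(v_n)]\big|+\big|[x_n-v_n]\big|+[(v_n-v_n^\pm)^2]\le C\big(R^{-1/4}+\sqrt{RD}\big).
\end{equation}

It remains to identify the mean spin. If $n\pm R\in I$, then
\[
\pi_{n\pm R}=\pi_n\exp\big(\pm\beta R(v_n^\pm-p_n)+O(\beta)\big).
\]
The left hand sides sum to at most one. Thus $[(p_n-v_n^-)_+]\le C/(\beta R)=CR^{-1/4}$. If $S+R\subset I$, then also $[(v_n^+-p_n)_+]\le CR^{-1/4}$. Both claims now follow from~\eqref{e_marker_3}, the Cauchy-Schwarz inequality and Young's inequality.
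\end{proof}

\subsection{Proof of Proposition~\ref{p_dirac}}\label{s_dirac}

From $H_n-H_{n-1}=X_n$ and $\cL H_n=-j_n$ we get
\[
\partial_\theta h=\int m\,\lambda_z(dm),\qquad \partial_th=-\int f\,d\lambda_z .
\]
So it suffices to show that $\lambda_z$ is a Dirac mass. Almost every $z$ is a point of differentiability of~$h$ and a Lebesgue point of~$\lambda$, and satisfies $\cD(B_r(z))=O(r^2)$. After a blow-up at such a point we may assume that $\cD=0$, that $\lambda$ is constant, and that
\[
h(t,\theta)=u\theta-t\int f\,d\lambda,\qquad u=\int m\,\lambda(dm).
\]
By symmetry we may also assume $u\ge0$. We now use running maxima to decompose~$\lambda$, in the spirit of the rising sun lemma and the Az\'ema-Yor embedding.

Fix a rational $p\in(-1,u)$. For an integer $l\in[0,L/4]$, let $G_l$ and $\pi_n$ be given by~\eqref{e_softmax} with $I=[n_0,l]$, $n_0=\lceil-L/4\rceil$ and $\phi_n=pn$. Let $\langle\cdot\rangle$ denote the expectation under $\mu_t$, averaged over $t\in[0,1]$ and over~$l$. The function $h-p\theta$ is strictly increasing in~$\theta$. So with $\QQ$-probability tending to one, the weights $\pi_n$ with $n\le n_0+R$ are exponentially small in~$L$, uniformly in $t$ and~$l$.

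By~\eqref{e_dynkin},
\begin{equation}\label{e_avg_1}
\Big\langle\sum_n\pi_nj_n\Big\rangle=\int f\,d\lambda+O(\beta)+o(1).
\end{equation}
Shifting the summation index gives
\[
e^{-\beta(G_l-G_{l-1})}=\sum_{n_0<n\le l}\pi_ne^{-\beta(x_n-p)} .
\]
We take logarithms and sum over~$l$. The increments $G_l-G_{l-1}$ add up to $(u-p)L/4+o(L)$. Hence
\begin{equation}\label{e_avg_2}
\Big\langle\sum_n\pi_nx_n\Big\rangle=u+O(\beta)+o(1).
\end{equation}

Let $v$ be the mean spin in $(l-R,l]$, and let
\[
w^p=\sum_{n\le l-R}\pi_n\in[0,1].
\]
Increasing $p$ moves weight to the left, so $w^p$ is non-decreasing in~$p$. We apply~\eqref{e_marker_2} with $S=[n_0+R,l-R]$, and~\eqref{e_marker_1} with $S=(l-R,l]$ and $v_n=v$. Since $\cD=0$, the time averages of the terms $C_RD$ tend to zero. Up to errors that vanish as $L\to\infty$ and then $R\to\infty$, the left hand sides of~\eqref{e_avg_1} and~\eqref{e_avg_2} are therefore
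\[
\langle w^pf(p)+(1-w^p)f(v)\rangle\qquad\text{and}\qquad\langle w^pp+(1-w^p)v\rangle ,
\]
and $\langle(1-w^p)(p-v)_+\rangle$ tends to zero.

We pass to a subsequential limit in law of $v$ and all the $w^p$, in the same order, and keep the notation. The limit $v$ has law $\lambda$ by Definition~\ref{d_scaling}(iii). We obtain $w^p=1$ on $\{v<p\}$, and
\begin{equation}\label{e_barycenter}
\langle w^p\,\Psi(v)\rangle=\Psi(p)\,\langle w^p\rangle\qquad\text{whenever $\Psi(m)-m^3$ is affine.}
\end{equation}

First let $p<p'<0$ and $\Psi(m)=(m+p)^2(m-2p)$. This function is non-negative for $m\ge p$, and $w^{p'}-w^p\ge0$ vanishes on $\{v<p\}$. So~\eqref{e_barycenter}, applied to $p$ and to~$p'$, gives
\[
\Psi(p')\langle w^{p'}\rangle\ge\Psi(p)\langle w^p\rangle .
\]
Let $\omega=\lim_{p'\uparrow0}\langle w^{p'}\rangle$. Since $\Psi(0)=2|p|^3$ and $\Psi(p)=4|p|^3$, we get $\omega\ge2\langle w^p\rangle$. Letting $p\uparrow0$ gives $\omega=0$. Hence $v\ge0$ almost surely.

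Next let $0<p<u$ and $\Psi(m)=(m-p)^2(m+2p)$. Then $\langle w^p\Psi(v)\rangle=0$ by~\eqref{e_barycenter}. The integrand is non-negative, and it is positive on $\{v<p\}$. Hence $v\ge p$.

Altogether $v\ge u$ almost surely. As $v$ has mean~$u$, we conclude that $\lambda=\delta_u$. \qed

\subsection{Proof of Proposition~\ref{p_entropy}}\label{s_entropy}

We combine the two-scale decomposition of the entropy (cf.~\cite{GOVW,Kos}) with a localized form of Yau's relative entropy inequality~\cite{Yau}.

Fix $a<b<a+\frac12$, values $m_a,m_b\in(-1,1)$ and a small $\tau>0$. Let $\bar u:\R\to(-1,1)$ be smooth, equal to $m_a$ on $(-\infty,a]$ and to $m_b$ on $[b,\infty)$. Put $\sigma=s'(\bar u)$ and $\sigma_n=\sigma(n/L)$. Let $\nu$ be the product measure on $\{-1,1\}^\Z$ with means $\bar u(n/L)$. We write
\[
s(u|m)=s(u)-s(m)-s'(m)(u-m),\qquad \Lambda=[L(a-c_*\tau),L(b+c_*\tau)]\cap\Z ,
\]
where $c_*$ is a large universal constant. Let $\mu_t^\Lambda$ be the marginal of $\mu_t$ on~$\Lambda$.

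\emph{Step 1: The entropy of $\mu_t^\Lambda$.} Tile $\Lambda$ by blocks $B$ of $R$ sites, up to $2R$ remaining sites, and let $v_B$ be the mean spins. Conditioned on the $v_B$, the measure $\nu_0$ is a product of uniform measures on finite sets that are connected by exchanges. By tensorization it satisfies a logarithmic Sobolev inequality with a constant depending only on~$R$. Moreover, $\nu_0(v_B=m)\ge e^{-Rs(m)}/(R+1)$ for each possible value~$m$. The additivity of the entropy and the convexity of $D_n$ give
\[
\Ent(\mu_t^\Lambda|\nu_0)\le\sum_B\big(R\,\mu_t(s(v_B))+\ln(R+1)\big)+C_R\sum_{n\in\Lambda}D_n(\mu_t)+2R .
\]
We average over the $R$ tilings, use Proposition~\ref{p_dirac}, and let $L\to\infty$ and then $R\to\infty$. After changing the reference measure, we find for non-negative test functions $\chi(t)$ that
\begin{equation}\label{e_ent_1}
\limsup\frac1L\int\chi\,\Ent(\mu_t^\Lambda|\nu)\,dt\le\int\chi\int_{a-c_*\tau}^{b+c_*\tau}s(u|\bar u)\,d\theta\,dt .
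\end{equation}

\emph{Step 2: A Feynman-Kac identity.} Consider the dynamics on~$\Z$. For local $F$, a change of variables and~\eqref{e_telescope} give $\nu(\cL F)=\nu(WF)$, where
\[
W=W_0-\nu(W_0),\qquad W_0=\sum_nc_n(x^n)\big(e^{(\sigma_{n+1}-\sigma_n)(x_n-x_{n+1})}-1\big).
\]
Indeed, the two boundary terms of the telescoping sum are independent of $F$ under~$\nu$. They contribute a constant, which is identified by taking $F=1$. The function $W$ is local, and local functions form a core for~$\cL$. Hence the process $\tilde X$ on $\Z$ started from $\nu$ satisfies
\begin{equation}\label{e_fk}
\E_\nu\Big[\exp\Big(-\int_0^{L\tau}W(\tilde X(r))\,dr\Big)F(\tilde X(L\tau))\Big]=\nu(F).
\end{equation}
Since $c_n(x^n)(x_n-x_{n+1})=-j_n(x^n)$ has mean $-f(m)$ under $\nu_m$, Proposition~\ref{p_dirac} gives
\begin{equation}\label{e_ent_2}
\int_t^{t+\tau}\mu_r(W)\,dr\ \to\ -\int_t^{t+\tau}\!\!\int_a^b\sigma'\big(f(u)-f(\bar u)\big)\,d\theta\,dr .
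\end{equation}

\emph{Step 3: Localization.} We define a second law for~$\tilde X$. Take from $\QQ$ the spins in $\Lambda$ at time $Lt$ and the clocks in $\Lambda$ during $[Lt,L(t+\tau)]$. Outside $\Lambda$, use independent spins with law $\nu$ and independent clocks. Under $\PP$, the clocks after time $Lt$ are independent of $X(Lt)$. By the chain rule, the entropy of the new law relative to that in~\eqref{e_fk} is therefore at most
\[
\Ent(\mu_t^\Lambda|\nu)+\Ent(\QQ|\PP)=\Ent(\mu_t^\Lambda|\nu)+o(L).
\]
A discrepancy between two copies of the process advances by at most three sites per clock ring. So if $c_*$ is large, $\tilde X$ and the original process agree near $[La,Lb]$ during the whole time interval, with probability tending to one.

We apply the entropy inequality to~\eqref{e_fk} with $F=\exp\sum_{n/L\in[a,b]}g(n/L)x_n$, where $g$ is continuous:
\[
\mu_{t+\tau}(\ln F)-\ln\nu(F)\le\Ent(\mu_t^\Lambda|\nu)+L\int_t^{t+\tau}\mu_r(W)\,dr+o(L).
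\]
We divide by $L$, pass to the limit using~\eqref{e_ent_1} and~\eqref{e_ent_2}, and optimize over a countable dense set of functions~$g$. For almost every $t$ this gives
\[
\int_a^bs(u(t+\tau)|\bar u)\le\int_{a-c_*\tau}^{b+c_*\tau}s(u(t)|\bar u)-\int_t^{t+\tau}\!\!\int_a^b\sigma'\big(f(u)-f(\bar u)\big).
\]

\emph{Step 4: Conclusion.} We insert $f(u)=-\partial_th$, integrate by parts in~$\theta$, and use $\sigma'f(\bar u)=(\sigma f(\bar u)-q(\bar u))'$. The result is
\[
\int_a^b\frac{s(u(t+\tau))-s(u(t))}\tau\,d\theta+q(m_b)-q(m_a)\le\rho(t,a)+\rho(t,b),
\]
where
\begin{multline*}
\rho(t,\theta)=|s'(m_\theta)|\,\Big|\frac{h(t+\tau,\theta)-h(t,\theta)}\tau+f(m_\theta)\Big|\\
+\frac1\tau\int_{|y|\le c_*\tau}s(u(t,\theta+y)|m_\theta)\,dy .
\end{multline*}
Both sides are continuous in $(a,b,m_a,m_b)$, so the exceptional set of times can be chosen independently of these parameters. We may thus take $m_\theta=(1-\delta)u(t,\theta)$ with $0<\delta<\frac12$. As $\tau\to0$, the function $\rho$ converges in $L^1_{loc}$ to a function bounded by $C\delta\ln(1/\delta)$. Letting $\delta\to0$, we obtain
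\[
\partial_t\int_a^bs(u)\,d\theta+q(u(t,b))-q(u(t,a))\le0
\]
as a distribution in $(t,a,b)$. It remains to divide by $b-a$ and let $b-a\to0$. \qed

\section{Proof of Theorem~\ref{t_extrema}}\label{s_extrema}

The heart of the proof is the following statement.

\begin{proposition}[Maxima do not grow]\label{p_nogrowth}
Let $h$ be a limit point, $0\le t_1<t_2\le T$ and $0<b-a<1$. Assume that for each $t\in[t_1,t_2]$ the maximum $M(t)$ of $h(t,\cdot)$ on $[a,b]$ is attained only in $(a,b)$. Then $M(t_2)\le M(t_1)$. Likewise, minima that are attained only in the interior do not decrease.
\end{proposition}

The idea is that a growing maximum must carry dissipation. This forces it to sit on a shock, and such a shock would violate the entropy inequality. We first deduce the theorem. Section~\ref{s_aux_extrema} collects auxiliary results, and Section~\ref{s_nogrowth} proves the proposition.

\begin{proof}[Proof of Theorem~\ref{t_extrema}]
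(i) Put a marker at the site $\lfloor N\theta_0\rfloor$ at time~$Nt_0$. If the marker is at $n$ and the drive exchanges the spins at $n$ and $n+1$, move the marker to $n-2$. Before this move we have $x_{n-1}+x_n=0$, that is, $H_{n-2}=H_n$. So the height at the marker changes only when the noise clock at its current position rings, and then by at most two. The rings of the drive clock and of the noise clock at the current position form Poisson processes of rates $1$ and~$\gamma$.

For each $\eps>0$, the probability of $\{\|h^N-h\|_T\le\eps\}$ is bounded below along a subsequence. Hence there are realizations along which $h^N\to h$ and both Poisson processes obey the law of large numbers. A limit of the rescaled marker paths is a $\gamma$-tracer.

(ii) If $h(t,\cdot)$ is monotone, both quantities have their smallest possible value at time~$t$, because $\int_0^1u\,d\theta$ is conserved. Otherwise, $\int_0^1|u(t)|\,d\theta$ is the supremum of $\sum_i|y_{i+1}-y_i|$ over all zigzags of $h(t,\cdot)$, where $y_i=h(t,\theta_i)$.

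Fix such a zigzag. Let $\mathcal T$ be the set of times $t'\le t$ for which there are points $\theta_1'\le\dots\le\theta_{2l+1}'=\theta_1'+1$ with
\[
(-1)^i\big(h(t',\theta_i')-y_i\big)\ge0\qquad\text{for all }i.
\]
These points form a zigzag of the same length with at least the same variation. So we need to show that $\mathcal T=[0,t]$.

The set $\mathcal T$ contains~$t$. It is closed, since the points $\theta_i'$ stay bounded (after an integer shift if $h$ is periodic). Let $0<t'\in\mathcal T$ and $0<2\delta<\min_i|y_{i+1}-y_i|$. Let $(a_i,b_i)$ be the component of $\{(-1)^i(h(t',\cdot)-y_i)>-\delta\}$ that contains~$\theta_i'$. The intervals $[a_i,b_i]$ are disjoint, ordered and shorter than one. For even $i$, the maximum of $h(t',\cdot)$ on $[a_i,b_i]$ is at least $y_i$ and is attained only in the interior. The latter remains true at nearby times. By Proposition~\ref{p_nogrowth}, the maximum is at least $y_i$ at all slightly earlier times. The same argument applies to the minima for odd~$i$. Hence $\mathcal T$ contains a left neighborhood of~$t'$, and so $\mathcal T=[0,t]$.
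\end{proof}

\subsection{Auxiliary results}\label{s_aux_extrema}

\begin{lemma}\label{l_max}
Let $(h,\cD,\lambda)$ be a scaling limit, and let $[t_1,t_2]\times[a,b]$, $\phi$ and $M$ be as in~\eqref{e_dynkin}. Let $K$ be the set of points $(t,\theta)$ of the rectangle where $h-\phi=M(t)$. Assume that $K$ does not meet the sides $\theta=a$ and $\theta=b$. Then for every $\eps>0$
\[
M(t_2)-M(t_1)\le(t_2-t_1)\Big(\eps-\min_K\big(\partial_t\phi+f(\partial_\theta\phi)\big)\Big)+C_\eps\,\cD(K).
\]
\end{lemma}

\begin{proof}
We have $|\partial_\theta\phi|\le1$ on the compact set~$K$. Let $K'$ be a small closed neighborhood of~$K$, and let $S=\{n:(t,n/L)\in K'\}$. The total weight of the sites outside $S$ tends to zero in $\QQ$-probability. We insert~\eqref{e_marker_2}, with $p_n=\partial_\theta\phi(t,n/L)$, into~\eqref{e_dynkin}. Then we pass to the limit, shrink $K'$ to~$K$, and choose $R$ large in terms of~$\eps$.
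\end{proof}

\begin{lemma}\label{l_viscosity}
Let $(h,\cD,\lambda)$ be a scaling limit. On every open set of $\cD$-measure zero, $u=\partial_\theta h$ satisfies all of Kruzhkov's entropy inequalities.
\end{lemma}

\begin{proof}
Let $h-\phi$ have a strict local maximum at a point $z$ of the open set. Apply Lemma~\ref{l_max} to small rectangles with $z$ in the middle of the top side, short enough in time that $K$ avoids the lateral sides. Since $M(t_2)>M(t_1)$, we get $\partial_t\phi+f(\partial_\theta\phi)\le0$ at~$z$. The same holds for~$-h$, and $f$ is odd. So $h$ is a viscosity solution of $\partial_th+f(\partial_\theta h)=0$ in the open set.

By finite speed of propagation~\cite{CL}, $h$ agrees locally with the viscosity solution of a Cauchy problem with Lipschitz data. In one space dimension, the derivative of such a solution is the entropy solution~\cite{KR}.
\end{proof}

We also need the following special case of Vasseur's trace theorem~\cite{Vas}. It applies because the level sets of $f'$ have measure zero.

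\begin{lemma}[Vasseur]\label{l_trace}
Let $u$ be a bounded weak solution of~\eqref{e_euler} that satisfies all entropy inequalities in each of the half-planes $\{\pm(\theta-\alpha t)>0\}$. Then there are bounded functions $u_\pm(t)$ such that $u(t,\alpha t\pm y)\to u_\pm(t)$ in $L^1_{loc}(dt)$ as $y\downarrow0$ outside a null set.
\end{lemma}

\subsection{Proof of Proposition~\ref{p_nogrowth}}\label{s_nogrowth}

By symmetry it is enough to treat maxima, and by continuity we may assume $0<t_1<t_2<T$. Let $\cD$ be given by Lemma~\ref{l_scaling}(a). Suppose that $M(t_2)-M(t_1)=3\delta(t_2-t_1)$ with $\delta>0$.

\emph{Step 1: The maximum follows a Lipschitz curve.} Let $M_p(t)$ be the maximum of $h(t,\theta)-p\theta$ on $[a,b]$. It is Lipschitz in~$t$. Let $K_p$ be the set of points of the rectangle where it is attained. There is $p_0\in(0,\delta)$ such that, for $|p|<p_0$, the set $K_p$ avoids the lateral sides and
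\[
E_p=\{t\in(t_1,t_2):\ M_p'(t)+f(p)\ge2\delta\}
\]
has positive measure. We apply Lemma~\ref{l_max} with $\phi=p\theta$ and $\eps=\delta$ on all subintervals of $[t_1,t_2]$. By outer regularity the resulting inequality extends from intervals to Borel sets, and we get
\begin{equation}\label{e_cost}
\delta\,|B|\le C_\delta\,\cD\big(K_p\cap(B\times\R)\big)\qquad\text{for all Borel sets }B\subset E_p .
\end{equation}

Let $B_p$ be the set of $t\in E_p$ at which no maximizer for the slope $p$ is a maximizer for another slope. A maximizer for two slopes is a maximizer for all slopes in between. So it is enough to test the slopes $p\pm1/i$, $i\in\mathbb N$, and $B_p$ is a Borel set. The sets $K_p\cap(B_p\times\R)$ are pairwise disjoint, and $\cD$ is finite on the rectangle. By~\eqref{e_cost}, $|B_p|>0$ for at most countably many~$p$.

Fix $|p|<p_0$ with $|B_p|=0$. Then there are a slope $p'\neq p$ and a set $E\subset E_p$ of positive measure on which $p$ and $p'$ share a maximizer. This maximizer equals
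\[
Y(t)=\frac{M_p(t)-M_{p'}(t)}{p'-p},
\]
and $Y$ is Lipschitz on all of $[t_1,t_2]$.

\emph{Step 2: Blow-up.} Let $\Gamma$ be the graph of~$Y$. For $\mathcal H^1$-almost every $z\in\Gamma$ we have
\[
\cD(B_r(z))=O(r)\qquad\text{and}\qquad\cD(B_r(z)\setminus\Gamma)=o(r),
\]
see~\cite[Theorem~2.56]{AFP}. Choose such a point $z=(t_0,Y(t_0))$ for which $t_0\in E$ is a density point of $E$ and a point of differentiability of $Y$ and~$M_p$. Put $\alpha=Y'(t_0)$.

Let $(h_\infty,\cD_\infty,\lambda_\infty)$ be a blow-up at~$z$. Then $\cD_\infty$ is supported on the line $\theta=\alpha t$, and
\begin{equation}\label{e_touch}
h_\infty(t,\theta)\le p\theta+M_p'(t_0)\,t,\qquad\text{with equality on that line.}
\end{equation}
By Lemmas~\ref{l_viscosity} and~\ref{l_trace}, $\partial_\theta h_\infty$ has strong traces $u_\pm$ on the line. By Propositions~\ref{p_dirac} and~\ref{p_entropy}, $h_\infty$ satisfies~\eqref{e_weak} in the whole plane.

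Let $\ell(m)=\alpha(m-p)-M_p'(t_0)$. For almost every time we obtain
\begin{gather}
u_-\ge p\ge u_+,\qquad f(u_\pm)=\ell(u_\pm),\label{e_rh}\\
q(u_-)-q(u_+)\ge\alpha\big(s(u_-)-s(u_+)\big).\label{e_jump}
\end{gather}
Here the inequalities in~\eqref{e_rh} follow from~\eqref{e_touch}. The identities follow by differentiating $h_\infty$ along the line, which gives $\alpha u_\pm-f(u_\pm)=\alpha p+M_p'(t_0)$.

\emph{Step 3: The shock violates the second law.} Since $t_0\in E_p$, we have $f(p)-\ell(p)\ge2\delta$. In particular $u_->p>u_+$. The cubic $f-\ell$ has no quadratic term, so
\[
\ell(m)-f(m)=\tfrac12(u_--m)(m-u_+)(m+u_-+u_+).
\]
As $(u_--p)(p-u_+)\le1$, it follows that $p+u_-+u_+\le-4\delta$. Hence $u_-+u_+<0$. After an integration by parts,~\eqref{e_jump} reads
\[
\int_{u_+}^{u_-}s''\,(\ell-f)\,dm\ge0 .
\]
If $u_-\le0$, the integrand is negative. If $u_->0$, the integrand is negative on $(u_+,-u_-)$. Since $s''$ is even and $f$ is odd, the integral over $(-u_-,u_-)$ has the sign of
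\[
\ell(0)=-\tfrac12u_-u_+(u_-+u_+)<0 .
\]
Both cases are contradictory. \qed

\section{Proof of Theorem~\ref{t_main}}\label{s_main}

The remaining argument is deterministic. We unfold the height at its extrema and show that the unfolded function nearly solves a convex Hamilton-Jacobi equation. The entropy inequality survives the unfolding because $s$ and $q$ are even.

\subsection{Auxiliary results}

Define
\[
\kappa(v,w)=(v-w)\big(q(v)-q(w)\big)-\big(f(v)-f(w)\big)\big(s(v)-s(w)\big).
\]
Then $\kappa(-v,-w)=-\kappa(v,w)$. For $v,w\in[0,1]$, the bound $s''\ge1$ gives
\begin{equation}\label{e_kappa}
\begin{split}
\kappa(v,w)&=\frac12\int_w^v\!\!\int_w^v\big(s'(a)-s'(b)\big)\big(f'(a)-f'(b)\big)\,da\,db\\
&\ge\frac18(v+w)(v-w)^4 .
\end{split}
\end{equation}

The maximum and the minimum of two tracers are again tracers, and so are integer shifts of tracers. Hence tracers from finitely many ordered points can be chosen ordered, and they can be kept between two given tracers that enclose these points.

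\begin{lemma}[Stability]\label{l_stability}
Let $0\le\gamma\le1$. Let $h$ be Lipschitz on $[0,T]\times\R$, with $h(0)=h_0$ and with a periodic derivative $u=\partial_\theta h\in[-1,1]$. Assume that $h$ satisfies~\eqref{e_weak}, that a $\gamma$-tracer starts at every point, and that $\int_0^1|u|\,d\theta$ is non-increasing.
\begin{itemize}
\item[(a)] If $u(t)$ has at most $k$ sign changes for all~$t$, then $\|h-\bar h\|_T\le C_T\sqrt{k\gamma}$.
\item[(b)] If $\gamma=0$, then $h=\bar h$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\eta=8k\gamma$ in case~(a) and $\eta=0$ in case~(b). We may assume $\eta\le1$, since $\|h-\bar h\|_T\le CT$ in any case. Write $v=|u|$.

\emph{Step 1: Unfolding.} We construct a locally Lipschitz function $V$ with $V(0)=V_0$ and $\partial_\theta V=v$ such that
\begin{equation}\label{e_unfold}
|\partial_tV+f(v)|\le C_T\eta\quad\text{and}\quad|h-\Phi\circ V|\le C_T\eta\qquad\text{for }|\theta|\le T+2 .
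\end{equation}
If $k=0$, we take $V=\pm h$. Otherwise $2\gamma\le\eta$. We then fix a tracer $Y_*$ starting at $(0,0)$ and set
\[
V(t,\theta)=\int_{Y_*(t)}^\theta v(t,y)\,dy .
\]

Let $Y_1\le Y_2\le Y_1+1$ be tracers. We claim that $\int_{Y_1}^{Y_2}v\,d\theta$ decreases at rate at most~$\eta$. To see this, take a partition of $[Y_1(t),Y_2(t)]$ and follow its points along ordered tracers. Each increment of $h$ changes at rate at most~$4\gamma$. In case~(a), a partition into at most $k+1\le2k$ intervals realizes the variation of $h(t,\cdot)$. In case~(b), we take the supremum over all partitions.

Now let $Y$ be a tracer with $Y_*\le Y\le Y_*+1$. The claim applies to both $[Y_*,Y]$ and $[Y,Y_*+1]$, and the sum of the two integrals is non-increasing. So each of them is $\eta$-Lipschitz in time. By periodicity, at every point starts a tracer that stays between $Y_*+i$ and $Y_*+i+1$ for some integer~$i$, and along it $V$ is $(|i|+1)\eta$-Lipschitz. In particular $V$ is locally Lipschitz.

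Consider a point where both $h$ and $V$ are differentiable, and let $\alpha$ be a subsequential initial velocity of its tracer. Then
\[
|\partial_th+\alpha u|\le2\gamma,\qquad|\partial_tV+\alpha v|\le C_T\eta .
\]
Since $\partial_th=-f(u)$ a.e.\ and $f$ is odd, the first estimate in~\eqref{e_unfold} follows.

Given $(t,\theta)$, we can choose $|\theta_0|\le C_T$ with $V_0(\theta_0)=V(t,\theta)$, because $\int_0^1v(t)\le\int_0^1|\zeta_0|$. Let $Y$ be the above tracer from $(0,\theta_0)$. Then
\[
|h(t,\theta)-h(t,Y(t))|\le|V(t,\theta)-V(t,Y(t))|\le C_T\eta .
\]
Moreover, $h(t,Y(t))$ differs from $h_0(\theta_0)=\Phi(V(t,\theta))$ by at most $2\gamma T$. This is the second estimate in~\eqref{e_unfold}.

\emph{Step 2: Viscosity inequalities.} The flux $f$ is convex on $[0,1]$. By mollification and Jensen's inequality,~\eqref{e_unfold} implies $\partial_tV+f(\partial_\theta V)\le C_T\eta$ in the viscosity sense.

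For the opposite inequality we use the argument of De Lellis, Otto and Westdickenberg~\cite{DOW} and keep track of the error. Let $V-\phi$ have a strict local minimum with value zero at~$z$. For small $\eps>0$, let $\chi=(\eps-V+\phi)_+$ near $z$ and $\chi=0$ elsewhere. This is a Lipschitz function with compact support. Let $\langle\cdot\rangle$ be the average over $\{\chi>0\}$, and let $\varrho$ be the distribution of $v$ under this average. From $\langle\nabla\chi\rangle=0$ we get, as $\eps\to0$,
\begin{equation}\label{e_means}
\langle v\rangle=\partial_\theta\phi(z)+o(1),\qquad|\langle f(v)\rangle+\partial_t\phi(z)|\le C_T\eta+o(1).
\end{equation}
Up to errors $C_T\eta+o(1)$, we thus have $\partial_\theta\chi=\langle v\rangle-v$ and $\partial_t\chi=f(v)-\langle f(v)\rangle$ on $\{\chi>0\}$. Since $s$ and $q$ are even, the entropy inequality gives $\langle s(v)\partial_t\chi+q(v)\partial_\theta\chi\rangle\ge0$. Therefore
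\[
\frac12\iint\kappa\,d\varrho\,d\varrho=\Cov(v,q(v))-\Cov(f(v),s(v))\le C_T\eta+o(1).
\]
With $p=\langle v\rangle$, the Cauchy-Schwarz inequality and~\eqref{e_kappa} yield
\begin{align*}
\langle f(v)\rangle-f(p)&=\tfrac12\langle(v-p)^2(v+2p)\rangle\le\langle(v-p)^2(v+p)\rangle\\
&=\frac12\iint(v+w)(v-w)^2\,\varrho(dv)\,\varrho(dw)\le C_T\sqrt\eta+o(1).
\end{align*}
In view of~\eqref{e_means}, we have shown $\partial_t\phi+f(\partial_\theta\phi)\ge-C_T\sqrt\eta$ at~$z$.

\emph{Step 3: Comparison.} The slopes of $V$ and $\bar V$ lie in $[0,1]$, where $|f'|\le1$. The comparison principle in the cone of dependence~\cite{CL} gives $\|V-\bar V\|_T\le C_T\sqrt\eta$. Since $\Phi$ is $1$-Lipschitz, the second estimate in~\eqref{e_unfold} finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t_main}}

The variables $\|h^N\|_T^2$ are uniformly integrable, because $H_0$ makes jumps of size two at rate at most two. Hence
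\[
\limsup_{N\to\infty}\E\,\|h^N-\bar h\|_T^2\le\sup\big\{\|h-\bar h\|_T^2:\ h\text{ is a limit point}\big\}.
\]
The estimate~\eqref{e_main_2} now follows from Theorem~\ref{t_weak}, Theorem~\ref{t_extrema} and Lemma~\ref{l_stability}(a).

We turn to~\eqref{e_main_1}. Let $\gamma_i\to0$, and let $h^i$ be a limit point for the noise strength~$\gamma_i$. By~\eqref{e_weak} the $h^i$ are uniformly Lipschitz, so a subsequence converges uniformly to a function~$h$. It suffices to show that $h=\bar h$. Write $u^i=\partial_\theta h^i$ and $u=\partial_\theta h$.

By the Arzel\`a-Ascoli theorem, a $0$-tracer of $h$ starts at every point. Following a partition of $[0,1]$ along ordered $0$-tracers shows that $\int_0^1|u(t)|\ge\int_0^1|\zeta_0|$. Together with Theorem~\ref{t_extrema}(ii) and lower semicontinuity, we obtain for all $t$
\begin{equation}\label{e_norm}
\int_0^1|u(t)|\,d\theta=\lim_{i\to\infty}\int_0^1|u^i(t)|\,d\theta=\int_0^1|\zeta_0|\,d\theta .
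\end{equation}
Let $\varrho_z$ be a Young measure generated by a subsequence of the~$u^i$. By~\eqref{e_norm}, we have $\int|m|\,\varrho_z(dm)=|\int m\,\varrho_z(dm)|$ almost everywhere. So $\varrho_z$ is supported in $[0,1]$ or in $[-1,0]$.

The distributions $\partial_ts(u^i)+\partial_\theta q(u^i)$ are non-positive and bounded in $W^{-1,\infty}$. By Murat's lemma~\cite{Mur} they are precompact in $H^{-1}_{loc}$. The div-curl lemma~\cite{Tar} gives $\iint\kappa\,d\varrho_z\,d\varrho_z=0$ almost everywhere. By~\eqref{e_kappa} and the oddness of~$\kappa$, the measure $\varrho_z$ is a Dirac mass.

Thus $u^i\to u$ strongly, and $h$ satisfies~\eqref{e_weak}. By~\eqref{e_norm}, all assumptions of Lemma~\ref{l_stability}(b) hold, and $h=\bar h$. \qed

\end{document}
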